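\documentclass{amsart}
\usepackage[hmargin=3.5cm,vmargin=3.5cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumerate}
\usepackage[linktocpage=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\per}{per}

\title[Gaussian Scaling Limits for the Quantum XY Model]{Gaussian Scaling Limits for the Quantum XY Model above the Upper Critical Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

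\begin{abstract}
The spin-$\frac12$ quantum XY model describes a lattice gas of hard-core bosons that undergoes Bose--Einstein condensation. We show that every scaling limit of its order parameter taken from the disordered side of the transition is Gaussian. This holds in dimensions $d\geq5$ at any temperature, and in dimensions $d\geq4$ for the ground state in a staggered potential. We give explicit rates and also treat long-range hopping. The main tool is a tree diagram bound for the dimer model on an arbitrary bipartite graph, whose proof uses no monotonicity of correlations.
\end{abstract}

\maketitle

\section{Introduction}

The spin-$\frac12$ quantum XY model on a finite set $\Lambda$ has the Hamiltonian
\begin{equation}\label{eq:H}
H=-\sum_{x\neq y}J_{xy}\,a_x^*a_y-\sum_x v_x\,a_x^*a_x,\qquad J_{xy}=J_{yx}\geq0,\quad v_x\in\R.
\end{equation}
Here $a_x^*$ and $a_x$ are the spin raising and lowering operators or, equivalently, the creation and annihilation operators of hard-core bosons. For nearest neighbour hopping on $\Z^d$ and $v=0$, Dyson--Lieb--Simon \cite{DLS} proved Bose--Einstein condensation at low temperature for $d\geq3$, and Kennedy--Lieb--Shastry \cite{KLS} proved it in the ground state for $d\geq2$. Aizenman--Lieb--Seiringer--Solovej--Yngvason \cite{ALSSY} added the staggered potential
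\begin{equation}\label{eq:stag}
v_x=\lambda(-1)^{x_1+\dots+x_d}.
\end{equation}
They showed that the condensate survives for small $\lambda$ and gives way to a Mott insulator for large $\lambda$. The model therefore has both a thermal and a quantum phase transition.

The renormalization group predicts that these transitions are \emph{trivial} in high dimension, in the sense that the rescaled order parameter becomes a Gaussian field. The predicted upper critical dimension is $4$ for the thermal transition and $3$ for the quantum one. For classical spins triviality above four dimensions is due to Aizenman \cite{Aiz} and Fr\"ohlich \cite{Fro}, whose result includes two-component fields. Aizenman and Duminil-Copin \cite{ADC} settled the Ising case in dimension four, and Panis \cite{Pan} treated long-range Ising models. Among quantum systems, Bj\"ornberg \cite{Bjo} established mean-field behaviour for the transverse field Ising model, which can be rewritten as a classical Ising ferromagnet. To our knowledge the question has remained open for the quantum XY model. We answer it in all dimensions above the upper critical one.

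To state the result we write $p=(x,t)$ for a site together with an imaginary time, and we consider the time-ordered correlations at inverse temperature $\beta$,
\[
S_n(p_1,\dots,p_n;q_1,\dots,q_n)=\langle a^*(p_1)\cdots a^*(p_n)\,a(q_1)\cdots a(q_n)\rangle,\qquad G=S_1 .
\]
The field is Gaussian if $S_n$ equals the Wick sum
\[
W_n(p_1,\dots,p_n;q_1,\dots,q_n)=\sum_{\pi\in\mathfrak S_n}\prod_{i=1}^nG(p_i,q_{\pi(i)}).
\]
Let $\Lambda=(\Z/\ell\Z)^d$ with $\ell\geq4$ even, and let $v$ be given by \eqref{eq:stag}. We take the hopping to be \emph{admissible with exponent} $\alpha$ (Definition \ref{def:adm}). Nearest neighbour hopping is admissible with $\alpha=2$, and $|x-y|^{-d-\alpha}$ is admissible with exponent $\alpha\in(0,2)$. We put $\sigma^1=a+a^*$ and
\[
\Gamma(p,q)=\langle\sigma^1(p)\sigma^1(q)\rangle=G(p,q)+G(q,p),\qquad \chi=\sum_{x\in\Lambda}\int_0^\beta\Gamma\big((x,t),(0,0)\big)\,dt .
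\]

Fields are averaged over a length $L$ and a time $\tau\geq0$. Let $\nu$ be the product of the counting measure on $Q_L=\{-L,\dots,L\}^d$ and the uniform probability measure on $[-\tau/2,\tau/2]$, which is a point mass if $\tau=0$. A \emph{test measure} is a complex measure $\mu$ such that $|\mu|$ is bounded by a translate of $\nu$. Each field is normalized by $\Sigma^{-1/2}$, where
\[
\Sigma=\iint\Gamma(p,q)\,\nu(dp)\,\nu(dq).
\]

\begin{theorem}\label{thm:main}
Let the hopping $J$ be admissible with exponent $\alpha$, and let $\lambda_0\geq0$. Assume that
\[
d>2\alpha\ \text{ and }\ 0<\beta\leq\infty,\qquad\text{or that}\qquad d>\tfrac32\alpha\ \text{ and }\ \beta=\infty .
\]
There is a constant $C=C(d,\alpha,J,\lambda_0)$ such that for all $|\lambda|\leq\lambda_0$, $1\leq L<\ell/2$, $\tau\geq0$, $n\geq2$ and all test measures $\mu_1,\dots,\mu_{2n}$,
\begin{equation}\label{eq:main}
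\Sigma^{-n}\left|\int(S_n-W_n)\,d\mu_1\cdots d\mu_{2n}\right|\leq C\,n!\binom n2\,\eta ,
\end{equation}
where
\begin{equation}\label{eq:eta}
\eta=L^{\frac32\alpha-d}+\beta^{-1}L^{2\alpha-d}+\ell^{-d}\big(\chi^{3/2}+\beta^{-1}\chi^2\big).
\end{equation}
For $\beta=\infty$ the terms containing $\beta^{-1}$ are omitted.
\end{theorem}

The last term of \eqref{eq:eta} accounts for the condensate, and it disappears in the thermodynamic limit whenever $\chi$ stays bounded. The other two terms do not involve $\chi$. They therefore remain small however close one is to the transition.

Let us call a family of correlation functions on $\Z^d$ a \emph{disordered state} if it is a limit $\ell\to\infty$ along which $\chi$ is bounded, or if it is a pointwise limit of such families with varying $\beta$ and $\lambda$. The second alternative includes the critical states reached from the disordered side (see Remark \ref{rem:critical}).

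\begin{corollary}\label{cor:main}
Under the assumptions of Theorem \ref{thm:main}, every disordered state satisfies \eqref{eq:main} with
\[
\eta=L^{\frac32\alpha-d}+\beta^{-1}L^{2\alpha-d}.
\]
Hence every scaling limit $L\to\infty$ of disordered states with $|\lambda|\leq\lambda_0$ and $\beta$ bounded away from $0$ obeys Wick's rule. Moreover, if $\tau=0$, $f\colon Q_L\to[-1,1]$ and $X=\Sigma^{-1/2}\sum_xf_x\sigma_x^1$, then
\[
\left|\langle e^{zX}\rangle-e^{z^2\langle X^2\rangle/2}\right|\leq C\,\eta\,|z|^4e^{|z|^2}\qquad\text{for all }z\in\C .
\]
\end{corollary}

For nearest neighbour hopping the rate is $L^{4-d}$ at positive temperature and $L^{3-d}$ in the ground state. The corollary also covers the ground state of the dipolar XY model in the plane, where $J_{xy}=|x-y|^{-3}$ and the rate is $L^{-1/2}$. It says nothing in the borderline dimensions $d=2\alpha$ and $d=\frac32\alpha$, and it does not identify the limiting covariance.

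Theorem \ref{thm:main} is deduced from a tree diagram bound. This inequality holds on every finite graph, in every potential, and hence at every density.

\begin{theorem}\label{thm:tree}
For every Hamiltonian \eqref{eq:H}, every $\beta<\infty$ and all points $p_1,\dots,q_n$ with distinct times,
\[
0\leq W_n-S_n\leq\sum_{\pi\in\mathfrak S_n}\sum_{i<j}T\big(p_i,p_j;q_{\pi(i)},q_{\pi(j)}\big)\prod_{k\neq i,j}G(p_k,q_{\pi(k)}).
\]
Here, with $x_s=(x,s)$,
\begin{align*}
T(p_1,p_2;q_1,q_2)={}&6\sum_{x\neq y}J_{xy}\int_0^\beta\big[G(p_1,x_s)G(p_2,y_s)+G(p_1,y_s)G(p_2,x_s)\big]G(x_s,q_1)G(x_s,q_2)\,ds\\
&+2G(p_2,p_1)G(p_1,q_1)G(p_1,q_2)+2G(p_1,p_2)G(p_2,q_1)G(p_2,q_2).
\end{align*}
\end{theorem}

The closest earlier work is the recent paper of Heeney, Lis, Ryan and Ueltschi \cite{HLRU}. They realize the quantum XY model as a limit of dimer models and prove the Simon--Lieb and Messager--Miracle-Sol\'e inequalities by switching paths between dimer configurations. They also express the hope that further parts of the classical theory can be carried over. We take from them the idea of passing through dimers. From \cite{Aiz,Fro} we take the form of the tree diagram bound and the idea of combining it with an infrared bound.

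The classical proofs of the tree diagram bound do not apply here. They use the Griffiths--Ginibre inequalities to compare a system from which a cluster or a path has been removed with the original system. The Griffiths type inequalities available for the quantum XY model \cite{Gal,BLU} give no such comparison. As stressed in \cite{HLRU}, correlations are not known to be monotone in the domain, and perhaps they are not.

Our proof avoids this comparison as follows. Each factor of a Wick term is represented by its own dimer configuration with two monomers, and all these configurations are superposed on \emph{one common} perfect matching. This produces one alternating path for each factor. If the paths are disjoint, they can be moved into the common matching simultaneously, which gives a contribution to $S_n$. If two of them meet, we cut both at their first common vertex and move only the initial segments. The common matching then carries four monomers, and it is controlled by the easy inequality $S_2\leq W_2$. In continuous time one more observation is needed. Three different edges meet at the cut, so one of them is a hopping edge, and its small weight turns the sum over the cut into an integral over time.

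Section \ref{sec:prelim} introduces the model, its dimer approximation and the infrared bound. In Section \ref{sec:tree} we prove the tree diagram bound, first for dimers and then for the quantum model. Section \ref{sec:limits} contains the proofs of Theorem \ref{thm:main} and Corollary \ref{cor:main}. Two propositions that are essentially known are proved in the appendices.

\section{Preliminaries}\label{sec:prelim}

\subsection{The Quantum XY Model}\label{sec:model}

The Hilbert space $\bigotimes_{x\in\Lambda}\C^2$ has the orthonormal basis $|X\rangle$ indexed by subsets $X\subseteq\Lambda$. We have $a_x^*|X\rangle=|X\cup\{x\}\rangle$ if $x\notin X$, and $a_x^*|X\rangle=0$ otherwise. In terms of Pauli matrices,
\[
a_x^*=\tfrac12(\sigma_x^1+i\sigma_x^2),\qquad a_x^*a_x=\tfrac12(1+\sigma^3_x).
\]
For operators $A_1,\dots,A_k$ and times $0\leq t_1<\dots<t_k<\beta$ we define
\[
\langle A_1(t_1)\cdots A_k(t_k)\rangle=\frac{\Tr\big(e^{-(\beta-t_k)H}A_ke^{-(t_k-t_{k-1})H}\cdots e^{-(t_2-t_1)H}A_1e^{-t_1H}\big)}{\Tr e^{-\beta H}} .
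\]
This is extended to be symmetric in the pairs $(A_i,t_i)$ and $\beta$-periodic in each time. By H\"older's inequality $|S_n|\leq1$. Since $H$ conserves the particle number, correlations with unequal numbers of $a$ and $a^*$ vanish.

Coinciding times matter in Theorem \ref{thm:main} only if $\tau=0$. They are understood as limits of distinct times in any fixed order, the same order being used in $S_n$ and $W_n$. The function $\Gamma$ is continuous also at coinciding times. For $\beta=\infty$ we take the limit $\beta\to\infty$ with $\Lambda$ and the times fixed, and $\chi$ denotes the upper limit of the susceptibilities. Theorem \ref{thm:main} is void if this upper limit is infinite.

\begin{definition}\label{def:adm}
Let $J\colon\Z^d\to[0,\infty)$ be summable and even in each coordinate, with $J(0)=0$. On $\Lambda=(\Z/\ell\Z)^d$ put $J_{xy}=\sum_{m\in\Z^d}J(x-y+\ell m)$ for $x\neq y$, and $J_{xx}=0$. We call $J$ \emph{admissible with exponent} $\alpha>0$ if the following hold.
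\begin{enumerate}[(i)]
\item Let $\ell\geq4$ be even, and let $\theta$ be a reflection of $\Lambda$ in a coordinate plane between sites, exchanging the halves $\Lambda_+$ and $\Lambda_-$. Then the matrix $(J_{x,\theta y})_{x,y\in\Lambda_+}$ is positive semidefinite.
\item There is $c>0$ such that for all $k\in[-\pi,\pi]^d$,
\[
\varepsilon(k)\coloneqq\sum_xJ(x)(1-\cos k\cdot x)\geq c|k|^\alpha .
\]
\end{enumerate}
\end{definition}

Condition (i) is reflection positivity. It holds for nearest neighbour hopping and for $J(x)=|x|^{-s}$ with $s>d$, see \cite{FILS}. Condition (ii) is elementary for the examples in the introduction.

\subsection{Dimers}\label{sec:dimers}

Consider a finite bipartite graph with black vertices $V_\bullet$, white vertices $V_\circ$ and positive edge weights $w_{ub}$. We put $w_{ub}=0$ if $ub$ is not an edge, and we assume that a perfect matching exists. The weight $w(M)$ of a matching $M$ is the product of its edge weights.

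For $\mathbf x\in V_\bullet^n$ and $\mathbf y\in V_\circ^n$ let $\Omega(\mathbf x;\mathbf y)$ be the set of matchings that cover all vertices except the \emph{monomers} $x_1,\dots,y_n$. This set is empty by convention if a vertex is repeated. The set of perfect matchings is denoted by $\Omega$. The monomer correlations are
\[
s_n(\mathbf x;\mathbf y)=\frac1Z\sum_{M\in\Omega(\mathbf x;\mathbf y)}w(M),\qquad Z=\sum_{M\in\Omega}w(M),\qquad g=s_1 .
\]

If $M$ and $M'$ are matchings, then the components of the symmetric difference $M\sd M'$ are alternating cycles and paths. The endpoints of the paths are the vertices covered by exactly one of the two matchings. For a component $K$, the sets $M\sd K$ and $M'\sd K$ are again matchings, with the same symmetric difference and the same product of weights. The next lemma is a standard use of this switching.

\begin{lemma}\label{la:gauss}
We have $s_n(\mathbf x;\mathbf y)\leq\sum_{\pi\in\mathfrak S_n}\prod_ig(x_i,y_{\pi(i)})$.
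\end{lemma}

\begin{proof}
Let $M\in\Omega(\mathbf x;\mathbf y)$ and $B\in\Omega$. The component $K$ of $M\sd B$ containing $x_1$ is a path whose first and last edges lie in $B$. It has odd length, so it ends at some $y_j$. The map $(M,B)\mapsto(M\sd K,B\sd K)$ is injective and preserves weights. It takes values in the union over $j$ of the sets $\Omega(\mathbf x\setminus x_1;\mathbf y\setminus y_j)\times\Omega(x_1;y_j)$. Thus
\[
s_n(\mathbf x;\mathbf y)\leq\sum_jg(x_1,y_j)\,s_{n-1}(\mathbf x\setminus x_1;\mathbf y\setminus y_j),
\]
and the claim follows by induction.
\end{proof}

We use the following variant of the dimer approximation of \cite{HLRU}. Let $N\geq2$ and $\delta=\beta/N$. The graph $\mathcal G_N$ has a black vertex $\bullet_{x,j}$ and a white vertex $\circ_{x,j}$ for each $x\in\Lambda$ and $j\in\Z/N\Z$. The vertex $\bullet_{x,j}$ is joined to
\begin{equation}\label{eq:edges}
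\begin{aligned}
&\circ_{x,j}&&\text{with weight }1,\\
&\circ_{x,j-1}&&\text{with weight }e^{\delta v_x},\\
&\circ_{y,j-1}&&\text{with weight }\delta J_{xy},\quad\text{for } y\neq x \text{ with } J_{xy}>0 .
\end{aligned}
\end{equation}
Edges of the third kind are called \emph{hopping edges}. We say that $\bullet_{x,j}$ and $\circ_{x,j}$ are located at $(x,\delta j)$.

\begin{proposition}\label{prop:approx}
Fix $H$ and $\beta<\infty$. The function $g$ on $\mathcal G_N$ is bounded uniformly in $N$. Suppose that the locations of $n$ black and $n$ white vertices of $\mathcal G_N$ converge, as $N\to\infty$, to points $p_1,\dots,p_n$ and $q_1,\dots,q_n$ with distinct times. Then their monomer correlation $s_n$ converges to $S_n(p_1,\dots,p_n;q_1,\dots,q_n)$.
\end{proposition}

\begin{proof}
This is done in Appendix \ref{app:approx}.
\end{proof}

In particular $S_n\geq0$ and $0\leq G\leq\Gamma$.

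\subsection{The Infrared Bound}\label{sec:ir}

Let $\Lambda$, $J$ and $v$ be as in Theorem \ref{thm:main}, with $\beta<\infty$. A unit translation followed by the exchange $a\leftrightarrow a^*$ preserves $H$ and maps $\sigma^1$ to its translate. Hence $\Gamma(p,q)=\Gamma(p-q)$. This function is even in space and in time. Its Fourier coefficients are
\[
\widehat\Gamma(k,\omega)=\sum_{x\in\Lambda}\int_0^\beta\Gamma(x,t)e^{-ik\cdot x-i\omega t}\,dt,\qquad k\in\tfrac{2\pi}\ell\Z^d\cap(-\pi,\pi]^d,\quad\omega\in\tfrac{2\pi}\beta\Z .
\]

\begin{proposition}\label{prop:ir}
Put $b_0=\chi$, and $b_k=2/\varepsilon(k)$ for $k\neq0$. Then
\[
0\leq\widehat\Gamma(k,\omega)\leq\min\left\{b_k,\ \frac{4(\norm J_1+|\lambda|)}{\omega^2}\right\}.
\]
\end{proposition}

\begin{proof}
This is the Gaussian domination of \cite{DLS,FILS,ALSSY} combined with a double commutator estimate. Appendix \ref{app:ir} gives the argument in our setting.
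\end{proof}

\section{The Tree Diagram Bound}\label{sec:tree}

In this section we first work on an arbitrary weighted bipartite graph as in Section \ref{sec:dimers}. Let $B\in\Omega$ and $A\in\Omega(x;y)$. Then $A\sd B$ contains exactly one path, which we denote by $K(A,B)$ and orient from $x$ to $y$. It traverses edges of $B$ from black to white and edges of $A$ from white to black. Its first and last edges belong to $B$. Consequently:
\begin{equation}\label{eq:partner}
\text{if a vertex lies on }K(A,B),\text{ then so does the edge of }B\text{ that covers it.}
\end{equation}

For black vertices $x_1\neq x_2$ and white vertices $y_1\neq y_2$ we define
\[
I(x_1,x_2;y_1,y_2)=\frac1{Z^3}\sum w(B)\,w(A_1)\,w(A_2).
\]
The sum runs over all $B\in\Omega$, $A_1\in\Omega(x_1;y_1)$ and $A_2\in\Omega(x_2;y_2)$ for which $K(A_1,B)$ and $K(A_2,B)$ have a common vertex. This quantity controls the deviation from Wick's rule.

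\begin{lemma}\label{la:disjoint}
If the vertices $x_1,\dots,y_n$ are distinct, then
\[
\sum_\pi\prod_ig(x_i,y_{\pi(i)})-s_n(\mathbf x;\mathbf y)\leq\sum_\pi\sum_{i<j}I(x_i,x_j;y_{\pi(i)},y_{\pi(j)})\prod_{k\neq i,j}g(x_k,y_{\pi(k)}).
\]
\end{lemma}

\begin{proof}
Consider tuples $(\pi,B,A_1,\dots,A_n)$ with $\pi\in\mathfrak S_n$, $B\in\Omega$ and $A_i\in\Omega(x_i;y_{\pi(i)})$. Give such a tuple the weight $Z^{-n-1}w(B)\prod_iw(A_i)$. The total weight is $\sum_\pi\prod_ig(x_i,y_{\pi(i)})$.

Call a tuple \emph{good} if the paths $K_i=K(A_i,B)$ are pairwise vertex-disjoint. For a good tuple put
\[
B'=B\sd(K_1\cup\dots\cup K_n)\in\Omega(\mathbf x;\mathbf y),\qquad A_i'=A_i\sd K_i\in\Omega .
\]
The product of the weights is unchanged. Because the paths are disjoint, every edge of $A_i'$ or $B'$ at a vertex of $K_i$ belongs to $K_i$. So $K_i$ is the component of $A_i'\sd B'$ that contains $x_i$. We can therefore recover all $K_i$, and with them $\pi$ and the original tuple, from $(B',A_1',\dots,A_n')$. Hence the good tuples have total weight at most $s_n(\mathbf x;\mathbf y)$.

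In any other tuple, $K_i$ meets $K_j$ for some $i<j$. This condition involves only $B$, $A_i$ and $A_j$. Summing freely over the remaining $A_k$ gives the right-hand side.
\end{proof}

To estimate $I$, we declare some of the edges to be \emph{light}. The only requirement is that each black vertex has at most two edges that are not light. For black vertices $x$ and $u$ put
\[
D(x,u)=\sum_{b}w_{ub}\,g(x,b),\qquad D'(x,u)=\sum_{b:\ ub\text{ light}}w_{ub}\,g(x,b).
\]

\begin{proposition}\label{prop:dimertree}
For $x_1\neq x_2$ and $y_1\neq y_2$ we have
\begin{align*}
I(x_1,x_2;y_1,y_2)\leq{}&3\sum_{u\in V_\bullet}\big[D(x_1,u)D'(x_2,u)+D'(x_1,u)D(x_2,u)\big]\,g(u,y_1)\,g(u,y_2)\\
&+D(x_2,x_1)\,g(x_1,y_1)\,g(x_1,y_2)+D(x_1,x_2)\,g(x_2,y_1)\,g(x_2,y_2).
\end{align*}
\end{proposition}

\begin{proof}
Let $(B,A_1,A_2)$ contribute to $I$, and put $K_i=K(A_i,B)$. Let $u$ be the first vertex of $K_1$ that lies on $K_2$. If $u$ were white, its partner in $B$ would precede it on $K_1$, and it would lie on $K_2$ by \eqref{eq:partner}. So $u$ is black. Let $P_i$ be the initial segment of $K_i$ from $x_i$ to $u$.

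\emph{Step 1: cutting at $u$.} Suppose first that $u\notin\{x_1,x_2\}$. Then $P_i$ ends with an edge $b_iu$ of $A_i$. Removing this edge and the vertex $u$ leaves a path $P_i^-$ from $x_i$ to $b_i$, which begins and ends with an edge of $B$. By the choice of $u$, the path $P_1^-$ does not meet $K_2$. In particular $P_1^-$ and $P_2^-$ are disjoint. We can thus define
\[
A_i'=A_i\sd P_i\in\Omega(u;y_i),\qquad B'=B\sd(P_1^-\cup P_2^-)\in\Omega(x_1,x_2;b_1,b_2).
\]
The edges of $P_i^-$ have been exchanged between $A_i$ and $B$, and the two edges $b_iu$ have been deleted. Therefore
\[
w(B)\,w(A_1)\,w(A_2)=w_{ub_1}w_{ub_2}\,w(B')\,w(A_1')\,w(A_2').
\]
Every edge of $A_i'$ or $B'$ at a vertex of $P_i^-$ belongs to $P_i^-$. Hence $P_i^-$ is the component of $A_i'\sd B'$ that contains $x_i$, and the original triple can be recovered from $u$ and $(B',A_1',A_2')$. So the triples with a given $u\notin\{x_1,x_2\}$ contribute to $I$ at most
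\[
g(u,y_1)\,g(u,y_2)\,U(u),\qquad\text{where}\quad U(u)=\sum_{b_1,b_2}w_{ub_1}w_{ub_2}\,s_2(x_1,x_2;b_1,b_2).
\]

\emph{Step 2: extracting a light edge.} Every matching in $\Omega(x_1,x_2;b_1,b_2)$ covers $u$. Summing over the partner of $u$ gives
\begin{equation}\label{eq:cover}
s_2(x_1,x_2;b_1,b_2)=\sum_{b_3}w_{ub_3}\,s_3(x_1,x_2,u;b_1,b_2,b_3),
\end{equation}
and thus
\[
U(u)=\sum_{b_1,b_2,b_3}w_{ub_1}w_{ub_2}w_{ub_3}\,s_3(x_1,x_2,u;b_1,b_2,b_3).
\]
The summand is symmetric in $b_1,b_2,b_3$. It vanishes unless these are three distinct neighbours of $u$, and then at least one of the edges $ub_i$ is light. Hence $U(u)$ is at most three times the part of the sum in which $ub_1$ is light. Applying \eqref{eq:cover} backwards and then Lemma \ref{la:gauss}, we find
\begin{align*}
U(u)&\leq3\sum_{b_1:\ ub_1\text{ light}}\ \sum_{b_2}w_{ub_1}w_{ub_2}\,s_2(x_1,x_2;b_1,b_2)\\
&\leq3\big[D'(x_1,u)D(x_2,u)+D(x_1,u)D'(x_2,u)\big].
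\end{align*}
This accounts for the first line of the asserted bound.

\emph{Step 3: the endpoints.} If $u=x_1$, then $P_1$ has no edges, and we perform the operation of Step 1 on $P_2$ only. This leaves $A_1\in\Omega(x_1;y_1)$ unchanged and produces
\[
A_2\sd P_2\in\Omega(x_1;y_2),\qquad B\sd P_2^-\in\Omega(x_2;b_2).
\]
The map is injective for the same reason as before, and it deletes the single edge $b_2x_1$. So these triples contribute at most $g(x_1,y_1)\,g(x_1,y_2)\,D(x_2,x_1)$. The case $u=x_2$ is handled in the same way with $P_1$ in place of $P_2$.
\end{proof}

\begin{remark}
One may declare all edges light, so that $D'=D$. Together with Lemma \ref{la:disjoint}, this gives a direct analogue of the bound of \cite{Aiz} for dimers on any bipartite graph. That version is too weak for the graphs $\mathcal G_N$, where the sum over $u$ would be of order $N$. Step 2 removes this divergence.
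\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:tree}]
On $\mathcal G_N$ we let the light edges be the hopping edges. By \eqref{eq:edges} each black vertex has exactly two other edges. Choose black vertices $x_i^N$ and white vertices $y_i^N$ whose locations converge to $p_i$ and $q_i$. They are distinct for large $N$. The inequality $S_n\leq W_n$ follows from Lemma \ref{la:gauss} and Proposition \ref{prop:approx}.

For the other inequality it suffices, by Lemma \ref{la:disjoint}, to show that the right-hand side of Proposition \ref{prop:dimertree} converges to $T(p_1,p_2;q_1,q_2)$. For $x\in\Lambda$ and $s\in[0,\beta)$ put $u=\bullet_{x,\lfloor s/\delta\rfloor}$. If $s$ differs from the times of $p_1,p_2,q_1,q_2$, then \eqref{eq:edges} and Proposition \ref{prop:approx} give
\[
g(u,y_i^N)\to G(x_s,q_i),\qquad D(x_i^N,u)\to2G(p_i,x_s),\qquad\frac{D'(x_i^N,u)}\delta\to\sum_{y\neq x}J_{xy}\,G(p_i,y_s).
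\]
All three quantities are bounded uniformly in $N$ and $s$. The sum over black vertices equals $\delta^{-1}\sum_x\int_0^\beta ds$. By dominated convergence, the first line of the bound therefore converges to the integral in $T$.

Finally, $D(x_2^N,x_1^N)\to2G(p_2,p_1)$ and $D(x_1^N,x_2^N)\to2G(p_1,p_2)$. This yields the two remaining terms of $T$.
\end{proof}

\section{Gaussian Scaling Limits}\label{sec:limits}

We return to the setting of Theorem \ref{thm:main}. Constants $C$ depend only on $d$, $\alpha$, $J$ and $\lambda_0$, and may change from line to line. Until the last step of the proof of Theorem \ref{thm:main} we assume $\beta<\infty$.

After integration against test measures, each leg of the tree diagram is bounded by a translate of the function
\[
m=\Gamma*\nu\qquad\text{on }\Lambda\times\R/\beta\Z .
\]
We estimate $m$ in $L^\infty$ by positivity, and in $L^2$ by the infrared bound. Norms refer to the counting measure in space and the Lebesgue measure in time.

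\begin{lemma}\label{la:sup}
We have $0\leq m*\nu\leq\Sigma$ and $\norm m_\infty\leq2^{d+1}\Sigma/|Q_L|$.
\end{lemma}

\begin{proof}
The measure $\nu$ is symmetric, so $\widehat\nu$ is real. By Proposition \ref{prop:ir} the Fourier coefficients $\widehat\Gamma\,\widehat\nu^2$ of $m*\nu$ are nonnegative and summable. Hence $m*\nu$ is maximal at the origin, where it equals $\Sigma$.

For $x\in Q_L$ we have
\[
(\mathbf 1_{Q_L}*\mathbf 1_{Q_L})(x)=\prod_{i=1}^d(2L+1-|x_i|)\geq2^{-d}|Q_L| .
\]
Likewise, the convolution square of the uniform probability measure on $[-\tau/2,\tau/2]$ is at least half of that measure. Thus $\nu*\nu\geq2^{-d-1}|Q_L|\,\nu$. Since $\Gamma\geq0$, it follows that $2^{-d-1}|Q_L|\,m\leq m*\nu\leq\Sigma$.
\end{proof}

\begin{lemma}\label{la:L2}
If $d>2\alpha$, then
\[
\norm m_2^2+\Sigma\leq C\,|Q_L|^2\,\eta .
\]
If only $d>\frac32\alpha$, the same holds after replacing the term $\beta^{-1}L^{2\alpha-d}$ in $\eta$ by $\beta^{-1}C_\ell$, where $C_\ell$ is independent of $\beta$.
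\end{lemma}

\begin{proof}
Let $\phi$ be the Fourier transform of $\mathbf 1_{Q_L}$ on $\Lambda$, so that $|\widehat\nu(k,\omega)|\leq|\phi(k)|$. By Parseval's identity,
\[
\norm m_2^2+\Sigma\leq\frac1{\ell^d}\sum_k|\phi(k)|^2\,\frac1\beta\sum_\omega\big(\widehat\Gamma(k,\omega)^2+\widehat\Gamma(k,\omega)\big).
\]
We insert Proposition \ref{prop:ir}, separate the term $\omega=0$, and compare the rest of the sum with an integral. For $r=1,2$ this gives
\[
\frac1\beta\sum_\omega\widehat\Gamma(k,\omega)^r\leq\frac{b_k^r}\beta+\frac1{2\pi}\int_\R\min\{b_k,C\omega^{-2}\}^r\,d\omega\leq\frac{b_k^r}\beta+Cb_k^{r-1/2}.
\]
Consequently
\begin{equation}\label{eq:ksum}
\norm m_2^2+\Sigma\leq\frac C{\ell^d}\sum_k|\phi(k)|^2\left(\frac{(1+b_k)^2}\beta+(1+b_k)^{3/2}\right).
\end{equation}
The term $k=0$ is at most $C|Q_L|^2\eta$, because $\phi(0)=|Q_L|$ and $\ell^{-d}\leq L^{-d}$.

For $k\neq0$ we have $1+b_k\leq C|k|^{-\alpha}$. Let $0<s<d$. We use $|\phi|\leq|Q_L|$ for $|k|\leq1/L$, and $\ell^{-d}\sum_k|\phi(k)|^2=|Q_L|$ for the other $k$. This gives
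\[
\frac1{\ell^d}\sum_{k\neq0}\frac{|\phi(k)|^2}{|k|^s}\leq\frac{|Q_L|^2}{\ell^d}\sum_{0<|k|\leq1/L}|k|^{-s}+L^s|Q_L|\leq C_s\,|Q_L|^2L^{s-d}.
\]
Taking $s=2\alpha$ and $s=\frac32\alpha$ proves the first claim. For the second claim we bound the terms of \eqref{eq:ksum} with $k\neq0$ that contain $\beta^{-1}$ by $\beta^{-1}C_\ell|Q_L|^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that the times are distinct almost everywhere with respect to $\mu_1\otimes\dots\otimes\mu_{2n}$. This is automatic if $\tau>0$. If $\tau=0$, we shift the measures slightly in time and pass to the limit afterwards.

Since $W_n-S_n\geq0$, the integral in \eqref{eq:main} does not decrease in modulus if we replace each $\mu_i$ by a translate $\nu_i$ of $\nu$ that dominates it. We then apply Theorem \ref{thm:tree} and bound $G$ by $\Gamma$. By Lemma \ref{la:sup}, each of the $n-2$ factors outside $T$ integrates to at most $\Sigma$.

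In the first line of $T$, integration turns the four factors into translates of $m$. We bound two of them by $\norm m_\infty$ and apply the Cauchy--Schwarz inequality to the other two. This gives at most $12\norm J_1\norm m_\infty^2\norm m_2^2$.

In each of the two remaining terms of $T$, we integrate first over the three outer points. Two factors are bounded by $\norm m_\infty$, and the last integration yields a value of $m*\nu$. Together these terms give at most $4\norm m_\infty^2\Sigma$.

By Lemmas \ref{la:sup} and \ref{la:L2}, the integral of $T$ is therefore at most
\[
C\,\frac{\Sigma^2}{|Q_L|^2}\big(\norm m_2^2+\Sigma\big)\leq C\,\Sigma^2\eta .
\]
There are $n!\binom n2$ terms in Theorem \ref{thm:tree}, so \eqref{eq:main} follows for $d>2\alpha$ and $\beta<\infty$.

For $\beta=\infty$ and $d>\frac32\alpha$ we use the second part of Lemma \ref{la:L2} and let $\beta\to\infty$ with $\ell$ fixed. The integrals converge by dominated convergence. The terms $\beta^{-1}C_\ell$ and $\beta^{-1}\chi^2$ tend to zero whenever the upper limit of $\chi$ is finite.
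\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Multiply \eqref{eq:main} by $\Sigma^n$. The quantity $\Sigma$ and the integral involve finitely many sites and bounded integrands, so they converge under pointwise limits. If $\ell\to\infty$ with $\chi$ bounded, the last term of \eqref{eq:eta} tends to zero. The resulting inequality does not contain $\chi$, and so it survives further limits. This proves the first assertion, and Wick's rule in the scaling limit follows since $\eta\to0$.

For the last assertion, note that the odd moments of $X$ vanish. Insert $\sigma^1=a+a^*$ into $\langle X^{2n}\rangle$. This produces $\binom{2n}n$ correlations of the form $S_n$, each with a prescribed order of the operators. The corresponding Wick sums add up to $(2n-1)!!\,\langle X^2\rangle^n$. Hence
\[
\big|\langle X^{2n}\rangle-(2n-1)!!\,\langle X^2\rangle^n\big|\leq C\,\eta\,\frac{(2n)!}{n!}\binom n2 .
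\]
Multiplying by $|z|^{2n}/(2n)!$ and summing over $n\geq2$ gives the bound $\frac12C\eta\,|z|^4e^{|z|^2}$.
\end{proof}

\begin{remark}\label{rem:critical}
The disordered states include states with arbitrarily large susceptibility as soon as there is a transition. To see this, fix $\beta$ and $\lambda$ and replace $J$ by $\kappa J$. For $\lambda=0$ this amounts to changing the temperature, and for $\beta=\infty$ to changing $\lambda$. For $\beta<\infty$, Duhamel's formula and $S_2\leq W_2$ give
\[
\partial_\kappa G(p,q)\leq\sum_{x\neq y}J_{xy}\int_0^\beta G(p,y_s)\,G(x_s,q)\,ds,\qquad\text{hence}\qquad\partial_\kappa\chi\leq2\norm J_1\chi^2 .
\]
The integrated form of this inequality persists for $\beta=\infty$. Let $\kappa_c$ be the infimum of those $\kappa$ for which $\sup_\ell\chi=\infty$. If $0<\kappa_c<\infty$, it follows that
\[
\sup_\ell\chi\geq\big(2\norm J_1(\kappa_c-\kappa)\big)^{-1}\qquad\text{for }\kappa<\kappa_c .
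\]
So the susceptibility diverges as $\kappa\uparrow\kappa_c$, while the estimate of Corollary \ref{cor:main} stays uniform and holds for all limiting states.
\end{remark}

\appendix

\section{\texorpdfstring{Proof of Proposition \ref{prop:approx}}{The Dimer Approximation}}\label{app:approx}

Fix a set of monomers in $\mathcal G_N$ and a matching that covers all other vertices. Let $X_j^-$ be the set of $x$ for which $\bullet_{x,j}$ is matched to level $j-1$. Let $X_j^+$ be the set of $x$ for which $\circ_{x,j}$ is matched to level $j+1$. For each pair $(x,j)$ there are four cases, and in each of them we define an operator $O_{x,j}$ at the site $x$.
\begin{itemize}
\item Neither $\bullet_{x,j}$ nor $\circ_{x,j}$ is a monomer. Then $x$ lies in neither of the sets $X_j^\pm$ if these two vertices are matched to each other, and in both otherwise. Put $O_{x,j}=1$.
\item Only $\bullet_{x,j}$ is a monomer. Then $x\in X_j^+\setminus X_j^-$. Put $O_{x,j}=a_x^*$.
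\item Only $\circ_{x,j}$ is a monomer. Then $x\in X_j^-\setminus X_j^+$. Put $O_{x,j}=a_x$.
\item Both are monomers. Then $x\notin X_j^-\cup X_j^+$. Put $O_{x,j}=a_xa_x^*$.
\end{itemize}
With $O_j=\prod_xO_{x,j}$, the matrix element $\langle X_j^+|O_j|X_j^-\rangle$ is the indicator function of these constraints.

The edges between the levels $j-1$ and $j$ form a bijection from $X_{j-1}^+$ to $X_j^-$. Put $r_{xx}=e^{\delta v_x}$, and $r_{xy}=\delta J_{xy}$ for $x\neq y$. The total weight of the bijections from $Y$ to $X$ is
\[
\langle X|R|Y\rangle\coloneqq\per\,(r_{xy})_{x\in X,\,y\in Y},
\]
which is understood to be $0$ if $|X|\neq|Y|$, and $1$ if both sets are empty. The total weight of all matchings with the given monomers is therefore
\[
\Tr(R\,O_{N-1}\cdots R\,O_1\,R\,O_0),
\]
and $Z=\Tr R^N$.

Bijections that use two or more hopping edges have weight $O(\delta^2)$. Those that use none give $1+\delta\sum_{x\in X}v_x+O(\delta^2)$ on the diagonal. Those that use exactly one move a particle from $y$ to an empty site $x$, with weight $\delta J_{xy}+O(\delta^2)$. Thus $R=1-\delta H+O(\delta^2)$, and
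\[
\max_{0\leq k\leq N}\norm{R^k-e^{-k\delta H}}\to0\qquad\text{as }N\to\infty .
\]
Since $\norm{O_j}\leq1$, and $O_j=1$ at levels without monomers, both assertions follow.\qed

\section{\texorpdfstring{Proof of Proposition \ref{prop:ir}}{The Infrared Bound}}\label{app:ir}

Let $A=\sum_xf_x\sigma_x^1$ with $f$ real. In an eigenbasis of $H$ with eigenvalues $E_i$ we have, for $\omega\in\frac{2\pi}\beta\Z$,
\[
\int_0^\beta e^{-i\omega t}\langle A(t)A(0)\rangle\,dt=\frac1{\Tr e^{-\beta H}}\sum_{i,j}|A_{ij}|^2\,\frac{(e^{-\beta E_j}-e^{-\beta E_i})(E_i-E_j)}{(E_i-E_j)^2+\omega^2}.
\]
For $\omega=0$ and $E_i=E_j$ the fraction is read as $\beta e^{-\beta E_i}$. The right-hand side is nonnegative and is largest at $\omega=0$. For $\omega\neq0$ it is at most $\omega^{-2}\langle[A,[H,A]]\rangle$.

The hopping term of $H$ equals $-\frac14\sum_{x\neq y}J_{xy}(\sigma_x^1\sigma_y^1+\sigma_x^2\sigma_y^2)$. Its first part commutes with $A$, and
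\[
\norm{[A,[\sigma_x^2\sigma_y^2,A]]}\leq8(f_x^2+f_y^2),\qquad\norm{[A,[a_x^*a_x,A]]}\leq4f_x^2 .
\]
Hence $\norm{[A,[H,A]]}\leq4(\norm J_1+|\lambda|)\norm f_2^2$. Choosing $f_x=\cos k\cdot x$, we obtain
\[
0\leq\widehat\Gamma(k,\omega)\leq\widehat\Gamma(k,0),\qquad\omega^2\,\widehat\Gamma(k,\omega)\leq4(\norm J_1+|\lambda|).
\]
As $\widehat\Gamma(0,0)=\chi$, it remains to show that $\widehat\Gamma(k,0)\leq2/\varepsilon(k)$ for $k\neq0$.

For $h\colon\Lambda\to\R$ put
\[
H(h)=\frac18\sum_{x,y}J_{xy}\Big[(\sigma_x^1-h_x-\sigma_y^1+h_y)^2+(\sigma_x^2-\sigma_y^2)^2\Big]-\frac12\sum_xv_x\sigma_x^3,
\]
and $\mathcal Z(h)=\Tr e^{-\beta H(h)}$. The operator $H(0)$ differs from $H$ by a constant. Choose a basis of $\C^2$ in which $\sigma^1$ and $\sigma^2$ are real, so that $\sigma^3$ is purely imaginary. Let $\theta$ be a reflection as in Definition \ref{def:adm}, and use it to identify the Hilbert spaces of $\Lambda_+$ and $\Lambda_-$. The reflection changes the sign of $v$, and complex conjugation changes the sign of $\sigma^3$. Diagonalizing the positive semidefinite matrix $(J_{x,\theta y})$, we can therefore write
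\[
-\beta H(h)=F(h)\otimes1+1\otimes\overline{F(h\circ\theta)}+\sum_iF_i(h)\otimes\overline{F_i(h\circ\theta)},
\]
where $F(h)$ and $F_i(h)$ depend only on the restriction of $h$ to $\Lambda_+$. The Trotter formula and the Cauchy--Schwarz inequality give, as in \cite{DLS,FILS},
\[
\mathcal Z(h)^2\leq\mathcal Z(h^+)\,\mathcal Z(h^-).
\]
Here $h^\pm$ is the $\theta$-invariant function that agrees with $h$ on $\Lambda_\pm$.

The function $\mathcal Z$ is invariant under adding constants to $h$. Since $\varepsilon(k)>0$ for $k\neq0$, it tends to zero at infinity modulo constants, and so it has a maximum. Take a maximizer $h$ with the least number of nearest neighbour pairs on which it takes different values. Suppose that there is such a pair, and let $\theta$ exchange its two sites. Then $h^+$ and $h^-$ are both maximizers, and one of them has fewer such pairs than $h$. This is a contradiction. Thus $h$ is constant, and $\mathcal Z\leq\mathcal Z(0)$.

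Let $E$ be the convolution operator with symbol $\varepsilon$. Then
\[
H(h)=H(0)-\frac12\sum_x(Eh)_x\,\sigma^1_x+\frac14\sum_xh_x(Eh)_x .
\]
For $h_x=\cos k\cdot x$, the second order term of the inequality $\mathcal Z(sh)\leq\mathcal Z(0)$ at $s=0$ reads
\[
\frac\beta4\,\varepsilon(k)^2\,\widehat\Gamma(k,0)-\frac\beta2\,\varepsilon(k)\leq0 .
\]
This is the required bound.\qed

\end{document}
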